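\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\scal}{scal}

\begin{document}

\title[Infinite generation for moduli spaces of psc-metrics]
{Infinitely generated homotopy groups of the moduli space of metrics of
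positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all $n\ge5$ and all $k\ge5$ the $k$-th homotopy group of the
space of metrics of positive scalar curvature on $S^n$, modulo the full
diffeomorphism group, has infinite rank. In dimensions at least five the same
holds for real and complex projective spaces, for lens spaces, and for the
product of any closed connected manifold with a sphere of dimension at least
two. In each of these dimensions we also find a manifold for which it holds
for all $k\ge3$.

The classes arise from families of metrics joining non-conjugate circle
actions. They remain linearly independent in the rational homology of the
moduli space of all Riemannian metrics.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
For a closed connected smooth manifold $M$, let $\Riem^+(M)\subset\Riem(M)$ be
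the spaces of metrics of positive scalar curvature (``psc-metrics'') and of
all Riemannian metrics, in the $C^\infty$-topology. Their quotients by the
full diffeomorphism group $\Diff(M)$ are the moduli spaces
$\M^+(M)\subset\M(M)$.

The first higher homotopy classes in such a space $\M^+(M)$ were found by
Botvinnik, Hanke, Schick and Walsh \cite{BHSW}. Most of their results concern
the \emph{observer} moduli space, where one divides only by the freely acting
group of diffeomorphisms fixing a tangent space. Using Hatcher's sphere
bundles, they show that its $4q$-th homotopy group is non-zero if $M$ admits a
psc-metric and $\dim M$ is odd and large compared with $q$. For the full
moduli space they prove that for each $d$ there is some manifold $M$ with
$\pi_{4q}\M^+(M)\neq0$ for $0<q\le d$. This manifold is built for the purpose.
It has infinite fundamental group and no circle action, and its dimension
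grows with $d$.

Much more is now known about $\Riem^+(M)$ and the observer moduli space. Index
theory gives elements of infinite order, by work of Hanke, Schick and Steimle
\cite{HSS}, Botvinnik, Ebert and Randal-Williams \cite{BERW} and Wiemeler
\cite{Wi2}. Sphere bundles outside the stable range were equipped with
psc-metrics by Ebert and Randal-Williams \cite{ERW} and by Botvinnik and
Watanabe \cite{BW}. Positive Ricci curvature is treated in \cite{BWW}, and the
space $\Riem^+(S^4)$ in \cite{KPT}.

There has been less progress on the higher homotopy groups of $\M^+(M)$.
Wiemeler \cite{Wi2} obtains non-trivial fundamental groups for the quotient by
orientation preserving diffeomorphisms, for certain highly connected
manifolds. Tuschmann and Wiemeler \cite{TW} obtain higher homotopy classes in
moduli spaces of non-negative Ricci curvature, for manifolds with a torus
factor. As far as we know, no group $\pi_k\M^+(M)$ with $k\ge2$ has been shown
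to be non-zero for a sphere, or for any other simply connected manifold.

\subsection{Moduli spaces and circle actions}
The difficulty with $\M^+(S^n)$ lies in the metrics with infinite isometry
group. In this paper these metrics are the source of the homotopy classes. Let
$\cS\subset\M=\M(M)$ be the set of their isometry classes. We write
\[
 \mu\colon\widehat\M=\Riem(M)\times_{\Diff(M)}E\Diff(M)\longrightarrow\M
\]
for the projection, and $\widehat Z=\mu^{-1}(Z)$ for $Z\subset\M$. The space
$\widehat\M$ carries a tautological $M$-bundle with a fiberwise metric. Every
$M$-bundle with a fiberwise metric over a finite complex is a pull-back of it.

We use the slice theorem \cite{Eb,Bo} in the following form. Let $g$ be a
metric with isometry group $G$. Then $\Diff(M)\to G\backslash\Diff(M)$ has
local sections. Moreover, every invariant neighborhood of the orbit of $g$
contains an open \emph{tube} $S\times_G\Diff(M)$, where $S$ is a convex
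invariant neighborhood of $0$ in a linear $G$-space. A tube deformation
retracts equivariantly onto the orbit of $g$, and all isometry groups
occurring in it are conjugate to subgroups of $G$.

\begin{definition}
A smoothly acting circle subgroup $A\subset\Diff(M)$ is \emph{maximal} if it
lies in no larger compact connected Lie group acting smoothly and effectively
on $M$. In this case $Z_A\subset\cS$ denotes the set of isometry classes of
$A$-invariant metrics, and $N(A)$ denotes the normalizer of $A$ in $\Diff(M)$.
\end{definition}

\begin{lemma}\label{lem:clopen}
If $A$ is maximal, then $Z_A$ is open and closed in $\cS$, and the structure
group of the tautological bundle over $\widehat Z_A$ reduces to $N(A)$.
\end{lemma}

\begin{proof}
By maximality, $[g]\in Z_A$ if and only if the identity component of the
isometry group of $g$ is conjugate to $A$. If this holds for $g$, it holds for
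each metric with infinite isometry group in a tube about $g$. If $[g]$ is in
the closure of $Z_A$, then a conjugate of $A$ preserves $g$, so $[g]\in Z_A$.
Finally, local sections give trivializations over $\widehat Z_A$ in which the
identity component of the isometry group of every fiber is $A$. Their
transition functions normalize $A$.
\end{proof}

\subsection{The results}
Homology and cohomology have rational coefficients unless stated otherwise.

\begin{theorem}\label{thm:sphere}
Let $n\ge5$ and let $h$ be the round metric on $S^n$. For every $k\ge5$ the
group $\pi_k(\M^+(S^n),[h])$ has infinite rank.
\end{theorem}

There is thus no stable range and no congruence condition on $n$ or $k$.
Theorem \ref{thm:sphere} is a special case of the next statement, applied to
the rotation of $S^n$ about $S^{n-2}$.

\begin{theorem}\label{thm:general}
Let $M$ be a closed connected manifold of dimension $n\ge5$. Let $h$ be a
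psc-metric invariant under an effective circle action whose fixed set has a
component $F$ of codimension two. Assume that
\begin{enumerate}
\item[(i)] the Euler class of the normal bundle of $F$ vanishes on $\pi_2(F)$,
or
\item[(ii)] the Euler characteristic of $F$ is non-zero.
\end{enumerate}
Then for every $k\ge5$ the Hurewicz map
\begin{equation}\label{eq:hur}
 \pi_k(\M^+(M),[h])\otimes\Q\longrightarrow H_k(\M(M))
\end{equation}
has infinite-dimensional image.
\end{theorem}

An invariant psc-metric exists for every action with a fixed component of
codimension two \cite{Wi1}. Case (i) covers $\R P^n$, lens spaces, and
$S^l\times X$ for $l\ge2$ and any closed connected $X$. Case (ii) covers
$\C P^l$. For special manifolds we can start in a lower degree.

\begin{theorem}\label{thm:three}
For each $n\ge5$ there is a closed $n$-manifold $M$ with a psc-metric $h$ such
that \eqref{eq:hur} has infinite-dimensional image for every $k\ge3$.
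\end{theorem}

In particular, a single $5$-manifold satisfies the conclusion of the theorem
of \cite{BHSW} on the full moduli space for all $d$ at once.

Here is the idea. Put $T=S^1$, let $V=\C^{m+1}$ have the scalar action, and
let $S^V=V\cup\{\infty\}$. A $T$-equivariant family of psc-manifolds over
$S^V$ defines a map from $S^V/T$, the suspension of $\C P^m$, to $\M^+(M)$.
The fibers over $0$ and $\infty$ carry circle actions. Suppose that one of
them is a maximal circle $A$ and that the other is not conjugate to it. Then
the top homology class of $S^V/T$ can be detected by the class of $\C P^m$ in
$\widehat Z_A$.

We construct such families by surgery. The basic observation is that a
crossing change for a knot in $\R^3\subset\R^3\times\C$ extends to a family of
embedded circles parametrized by $S(\R\oplus\C)=S^{\C}$. Commutators of
crossing changes give families over $S^V$, and loops of knots supply the
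remaining degrees. Section \ref{sec:surgery} contains the surgery method,
Section \ref{sec:families} the families, and Section \ref{sec:moduli} the
proofs of the theorems.

Several ingredients have earlier sources. Non-linear circle actions on spheres
coming from contractible manifolds, such as those of Mazur \cite{Ma}, are
classical; see Hsiang \cite{Hs}. Inserting commutators into knots is familiar
from the theory of finite type invariants \cite{St}, and our loop of knots is
Gramain's \cite{Gr}. Lemma \ref{lem:relative} is a relative version of the
comparison of $\widehat\M$ with $\M$ in \cite[Section 4]{BHSW}, where $\cS$ is
empty.

\begin{remark}
For spheres we do not settle the cases $n=4$ or $k\le4$. Our classes do not
lift to the observer moduli space, because the invariants which detect them
vanish on the image of $H_*(\widehat\M)$.
\end{remark}

\section{The surgery method in equivariant families}\label{sec:surgery}

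\subsection{Review of surgery on a single manifold}
Let $N$ be a closed $n$-manifold, let $\phi\colon S^p\times D^{q+1}\to N$ be
an embedding with $n=p+q+1$ and $q\ge2$, and let $N_\phi$ be the result of
surgery. Let $g_*=ds_p^2+g_{\mathrm{tor}}^{q+1}$ be the product of a round
metric and a torpedo metric. The psc-metrics with $\phi^*g=g_*$ form a
subspace of $\Riem^+(N)$ whose inclusion is a weak equivalence \cite{Ch,EF}.
Replacing $g_*$ by $g_{\mathrm{tor}}^{p+1}+ds_q^2$ therefore assigns to each
isotopy class of psc-metrics on $N$ an isotopy class on $N_\phi$, the
\emph{Gromov--Lawson class}. The construction of \cite{GL} represents this
class by changing the metric only in an arbitrarily thin tube. Applied to
$g_*$, it is $O(q+1)$-invariant; see \cite[Section 2.1]{BHSW}.

We also need the main theorem of \cite{Wa}.

\begin{theorem}[Walsh]\label{thm:walsh}
Let $N$ be closed and simply connected of dimension $n\ge5$. Consider a
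sequence of surgeries of codimension at least three whose trace is
$N\times[0,1]$. The metric obtained from a psc-metric $g$ on $N$ by the
corresponding Gromov--Lawson constructions is isotopic to $g$.
\end{theorem}

\subsection{Extension to equivariant families}
A \emph{psc-family} over a finite complex $B$ is a bundle $E\to B$ of closed
smooth $n$-manifolds with a continuous family of psc-metrics on the fibers.
Suppose that $T$ acts on a subcomplex $B'\subset B$. The family is
\emph{equivariant over $B'$} if this action is lifted to $E|_{B'}$ by
fiberwise isometries.

The following variant of the family surgery theorems of \cite{Wa,BHSW} has a
short proof by the conformal method, which goes back to Schoen and Yau
\cite{SY}; compare \cite{ADH}.

\begin{proposition}\label{prop:surgery}
Let $E\to B$ be a psc-family, equivariant over $B'$. Let
$\phi\colon B\times S^p\times D^{q+1}\to E$ be a fiberwise embedding, where
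$n=p+q+1$ and $q\ge2$. Assume that $\phi$ is equivariant over $B'$, with $T$
acting trivially on $S^p$ and orthogonally on $D^{q+1}$. Then the bundle
obtained by fiberwise surgery can be made into a psc-family, equivariant over
$B'$, whose fiber metrics lie in the Gromov--Lawson classes.
\end{proposition}

\begin{proof}
We describe the construction on a fiber $(N,g)$. All constants are uniform
over $B$ and independent of the small parameter $\epsilon>0$. Let $r$ be the
radial coordinate of $D^{q+1}$. Fix a smooth function $\tau\colon\R\to[0,1]$
equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put
\[
 \tau_\epsilon=\tau(\log r/\log\epsilon),\qquad
 g_\epsilon=(1-\tau_\epsilon)g+\tau_\epsilon g_* .
\]
This metric is uniformly equivalent to $g$. It equals $g$ outside
$\{r\le\epsilon\}$ and $g_*$ on $\{r\le\epsilon^2\}$. On the region in
between, $1+|\nabla\tau_\epsilon|^2+|\nabla^2\tau_\epsilon|$ is bounded by a
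constant times $1/(r^2|\log\epsilon|)$. Hence on that region
\begin{equation}\label{eq:scal}
 \scal(g_\epsilon)\ge s_0-\frac{c_1}{r^2|\log\epsilon|},
\end{equation}
where $s_0>0$ is a lower bound for $\scal(g)$. Perform the $O(q+1)$-invariant
Gromov--Lawson construction on $g_*$ inside $\{r<\epsilon^2\}$, in the same
way in all fibers. Call the resulting metric $\hat g$.

If $a>0$ and $u(1)=0$, integration by parts gives
\[
 (q-1)\int_a^1u^2r^{q-2}\,dr=-a^{q-1}u(a)^2-2\int_a^1uu'r^{q-1}\,dr .
\]
By the Cauchy--Schwarz inequality this implies Hardy's inequality
$\int_a^1u^2r^{q-2}dr\le4\int_a^1(u')^2r^qdr$. Let
$N_\epsilon=N\setminus\{r<\epsilon^2\}$. Multiplying by a fixed cutoff
function and integrating over $S^p\times S^q$, we obtain
\[
 \int_{\epsilon^2\le r\le\epsilon}\frac{u^2}{r^2}
 \le c_2\int_{N_\epsilon}\bigl(|du|^2+u^2\bigr)
\]
for every smooth function $u$ on $N_\epsilon$. Together with \eqref{eq:scal}
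this shows that, for small $\epsilon$, the quadratic form
\[
 \int\Bigl(\tfrac{4(n-1)}{n-2}|du|^2+\scal(\hat g)u^2\Bigr)
\]
is positive definite on $N_\epsilon$. On the rest of $N_\phi$ the scalar
curvature is positive. So the conformal Laplacian $L$ of $\hat g$ is positive
definite. The unique solution of $Lu=1$ is then positive by the maximum
principle, and $u^{4/(n-2)}\hat g$ has scalar curvature $u^{-(n+2)/(n-2)}>0$.
Each step is continuous over $B$ and equivariant over $B'$.

To identify the isotopy class, join one fiber metric over each component of
$B$ by a psc-isotopy to a metric with $\phi^*g=g_*$. Choose $\epsilon$ small
enough for these paths as well. At the end of such a path $\hat g$ is a
psc-metric in the Gromov--Lawson class, and $(1-t+tu)^{4/(n-2)}\hat g$,
$t\in[0,1]$, is a psc-isotopy from it to our metric.
\end{proof}

\subsection{Three constructions}
A \emph{marking} of a family is a fiberwise embedding of
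$B\times D(\R^{n-2}\oplus\C)$ which is equivariant over $B'$. A marking
contains any number of disjoint smaller ones. By a \emph{standard sphere} we
mean a manifold isometric to $(S^n,g)$, with $g$ psc-isotopic to the round
metric. We apply Proposition \ref{prop:surgery} in three ways.

\smallskip\noindent\emph{Spheres from contractible manifolds.}
Let $U$ be a compact contractible manifold of dimension $n-1\ge4$. Choose a
handle decomposition with one $0$-handle and no $(n-1)$-handles. Rotation of
$D^2$ defines a $T$-action on $\p(U\times D^2)$ with fixed set $\p U$. A handle
of $U$ of index $\lambda\ge1$ gives an equivariant surgery along
$S^{\lambda-1}\times D(\R^{n-1-\lambda}\oplus\C)$, of codimension at least
three. Starting from the round sphere we obtain an invariant psc-metric on
$\p(U\times D^2)$.

\smallskip\noindent\emph{Spinning.}
For a closed connected manifold $X$ of dimension at least three and $l\ge1$,
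let $\sigma_lX$ be the result of surgery on $S^l\times X$ along
$S^l\times\mathrm{pt}$, with the product framing. Put $\sigma_0X=X$. Then
$\pi_1(\sigma_lX)=\pi_1(X)$, and $\sigma_lX$ is an integral homology sphere if
$X$ is one. Using the marking and the product metrics, we can apply $\sigma_l$
to a marked psc-family. The result is again marked, and the marked component
$X$ of the fixed set of a fiber is replaced by $\sigma_lX$.

\smallskip\noindent\emph{Connected sum.}
Marked families over $B_1$ and $B_2$ have a fiberwise connected sum. It is a
marked family over $B_1\times B_2$, equivariant over $B_1'\times B_2'$. On
marked fixed components it is again the connected sum.

\begin{lemma}\label{lem:standard}
The manifold $\p(U\times D^2)$ is a standard sphere. Spinning takes standard
spheres to standard spheres. The connected sum of $(M,h)$ with a standard
sphere lies in the path component of $[h]$ in $\M^+(M)$.
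\end{lemma}

\begin{proof}
The manifold $U\times D^2$ is contractible. Its boundary is simply connected,
since the dual handles have index at least three. By the $h$-cobordism theorem
the complement of the $0$-handle is $S^n\times[0,1]$, and Theorem
\ref{thm:walsh} gives the first claim. For the other two claims we may assume,
after isotopies, that the sphere is the union of two torpedoes, one of which
is the marked disc. Spinning then yields a mixed torpedo metric, which is
isotopic to the round metric \cite{Wa}. The connected sum replaces one torpedo
in $M$ by another.
\end{proof}

\section{Metrics of positive scalar curvature from Mazur manifolds}
\label{sec:families}

\subsection{The fixed sets}
Fix a hyperbolic knot $J\subset S^3$ whose complement has trivial isometry
group, for example $9_{32}$ \cite{KS}. Let $X_J$ be its exterior and
$\Lambda=\pi_1(X_J)$. By Mostow--Prasad rigidity, $\Out(\Lambda)=1$.

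Let $K$ be a framed knot in a closed orientable $3$-manifold whose exterior
$X_K$ is hyperbolic and not homeomorphic to $X_J$. Let $Y(K)$ be the result of
surgery on $K\#J$, where $J$ has framing zero. Then
\[
 Y(K)=X_K\cup X_J ,
\]
where meridian is glued to meridian, and the framing curve of $K$ to the
longitude of $J$. Indeed, the exterior of $K\#J$ is the union of $X_K$ and
$X_J$ along a meridional annulus, and the surgery identifies the two remaining
boundary annuli. We call the Dehn twist along the common torus, in the
direction of the meridian, the \emph{meridional twist}.

The manifold $Y(K)$ is Haken, hence aspherical. Its fundamental group $\Gamma$
is torsion-free, non-cyclic, freely indecomposable, and residually finite
\cite{He}.

\begin{lemma}\label{lem:groups}
The group $\Gamma$ has the following properties.
\begin{enumerate}
\item The centralizer of $\Lambda$ in $\Gamma$ is trivial, and every outer
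automorphism of $\Gamma$ has a unique representative fixing $\Lambda$
pointwise.
\item Some homomorphism $\Out(\Gamma)\to\Z$ is non-zero on the meridional
twist.
\item As the framing of $K$ varies, $\Gamma$ runs through infinitely many
isomorphism types.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Gamma=\Lambda*_P\Lambda'$ with $\Lambda'=\pi_1(X_K)$ and $P\cong\Z^2$.
Both $\Lambda$ and $\Lambda'$ have trivial center, and in both of them the
cusp subgroup $P$ is its own normalizer. The group $\Lambda$ fixes exactly one
vertex of the Bass--Serre tree. So its centralizer lies in $\Lambda$ and is
trivial.

An outer automorphism is induced by a homeomorphism \cite{Wd}. By uniqueness
of the torus decomposition, we may assume that this homeomorphism preserves
both pieces and a base point on the torus. On $\Lambda$ it induces an inner
automorphism preserving $P$, hence conjugation by an element of $P$. After
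correcting by this element we have a representative which fixes $\Lambda$
pointwise and preserves $\Lambda'$. This proves (1).

It also identifies $\Out(\Gamma)$ with the group of automorphisms of
$\Lambda'$ fixing $P$ pointwise. The kernel of the map from this group to the
finite group $\Out(\Lambda')$ consists of the conjugations by elements of $P$.
It is central, isomorphic to $P$, and contains the meridional twist as a
non-zero element. The transfer $\Out(\Gamma)\to P$ restricts on $P$ to
multiplication by the index. This gives (2).

An isomorphism between the groups for two framings is likewise induced by a
homeomorphism preserving the pieces. It preserves the longitude of $J$ up to
sign, so its restriction to $X_K$ takes one framing slope to the other. The
mapping class group of $X_K$ is finite, and (3) follows.
\end{proof}

By Myers' theorem \cite{My}, every knot in a closed orientable $3$-manifold is
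homotopic to one with hyperbolic exterior. Fix such a knot
$K\subset S^1\times S^2$ homotopic to $S^1\times\mathrm{pt}$. We have
$X_K\not\cong X_J$, because no surgery on a non-trivial knot in $S^3$ gives
$S^1\times S^2$ \cite{Ga}. Let $\cY$ be the collection of the manifolds $Y(K)$
for all framings of this knot. Each $Y\in\cY$ bounds the contractible manifold
obtained by attaching a $2$-handle to $S^1\times D^3$ along $K\#J$. So $Y$ is
a homology sphere, and $\pi_1(Y)$ is perfect and normally generated by the
meridian.

\subsection{A family over the disc}

\begin{proposition}\label{prop:twist}
For each $Y\in\cY$ there is a marked family $E(Y)\to D^2$ of standard
$5$-spheres which is equivariant over $\p D^2$, for the trivial action on
$\p D^2$. Its fixed sets form a $Y$-bundle over $\p D^2$ whose monodromy is the
meridional twist or its inverse.
\end{proposition}

\begin{proof}
Choose a chart $\R\times\R^2\subset S^1\times S^2$ meeting the framed tube of
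$K$ in $\R\times D^2$. Let $\iota\colon\R\times D^2\to\R\times\R^2$ be a
zero-framed long knot of type $J$, equal to the inclusion outside a compact
set. Let $R_\theta$ be the rotation of $\R^2$ through $\theta$. Inserting
$R_\theta\iota R_{-\theta}$ into $K$ gives a loop of framed knots
$\phi_\theta$ of type $K\#J$. The product with the identity of $\C$ is a loop
of equivariant embeddings
\[
 S^1\times D(\R^2\oplus\C)\longrightarrow
 (S^1\times S^2)\times\C\subset\p(S^1\times D^3\times D^2).
\]
Long knots in $\R^5$ are trivial, and $\pi_1SO(2)\to\pi_1SO(4)$ is onto. So
there is a compactly supported, non-equivariant isotopy from
$\iota\times\mathrm{id}_\C$ to an embedding of the form
$(s,y,z)\mapsto(s,R_{\alpha(s)}y,z)$. The latter commutes with $R_\theta$.
Conjugating the isotopy by $R_\theta$ therefore contracts our loop of
embeddings. Surgery on the resulting $D^2$-family of embeddings defines
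$E(Y)$. A small disc away from all the surgeries is a marking. The fibers over
$\p D^2$ are standard by Lemma \ref{lem:standard}, hence all fibers are.

To find the monodromy, take a compactly supported radial function $b$ on the
chart which equals $1$ on a ball containing the knotted part of $\iota$ and
decreases to $0$ across a shell. The isotopy $x\mapsto R_{\theta b(x)}x$
carries the tube of $\phi_0$ to that of $\phi_\theta$. In the coordinates
given by these embeddings, it rotates the boundary meridians through the
angles $\theta b$. We extend it over the surgery torus $D^2\times S^1$ by
extending $b$ to $D^2$, so that $b$ is $1$ on one side of a band and $0$ on the
other. At $\theta=2\pi$ the resulting diffeomorphism of $Y$ is the identity
outside a collar of $\p X_J$, across which the meridians make one full turn.
\end{proof}

\subsection{A family which changes the action}
Let $\Delta$ be an open $2$-disc with distinct points $p_0,\dots,p_l$, and put
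\[
 O=(\Delta\times\C)\setminus\{(p_1,0),\dots,(p_l,0)\},
\]
with base point $(p_0,0)$. The circle acts on $\C$, and the fixed set $O^T$ is
a punctured disc. Representation spheres have the base point $\infty$. For a
group $R$ we write $R_3=[[R,R],R]$.

\begin{lemma}\label{lem:samelson}
For each $w\in\pi_1(O^T)_3$ there is a based $T$-map
$\gamma\colon S^{\C^3}\to\Omega O$ such that the loop $\gamma_0$ in $O^T$
represents $w$.
\end{lemma}

\begin{proof}
Let $I_a\subset\pi_1(O^T)$ be the set of classes $[\gamma_0]$ of based
$T$-maps $\gamma\colon S^{\C^a}\to\Omega O$. Pointwise multiplication and
inversion of loops show that $I_a$ is a subgroup. A small sphere about
$(p_i,0)$ is a copy of $S(\R^2\oplus\C)=S^1\wedge S^{\C}$. Joining it to the
base point in $O^T$ and taking the adjoint, we see that $I_1$ contains a
standard generator around $p_i$. So $I_1=\pi_1(O^T)$.

Given based $T$-maps on $S^{\C^a}$ and $S^{\C^b}$, consider their pointwise
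commutator $S^{\C^a}\times S^{\C^b}\to\Omega O$. Its restriction to the wedge
is equivariantly null-homotopic, by the canonical contraction of a loop
followed by its inverse. So it is $T$-homotopic to a map factoring through
$S^{\C^a}\wedge S^{\C^b}=S^{\C^{a+b}}$. This is the Samelson product. During
the homotopy the loop at $(0,0)$ stays in $O^T$. Hence
$[I_a,I_b]\subset I_{a+b}$.
\end{proof}

\begin{proposition}\label{prop:change}
Let $Y\in\cY$. There is a marked equivariant family $E'\to S^{\C^3}$ of
standard $5$-spheres with the following property. The fixed set over $\infty$
is $Y$, the fixed set over $0$ is a connected $3$-manifold $Y'$, and
\begin{equation}\label{eq:count}
 |\Hom(\pi_1Y',Q)|>|\Hom(\pi_1Y,Q)|
\end{equation}
for some finite group $Q$.
\end{proposition}

\begin{proof}
Let $W=(S^1\times D^3)\,\natural\,(S^1\times D^3)$. Let $K_1\subset\p W$ be the
framed knot $K\#J$ in the first summand which yields $Y$, and let $K_2$ be
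$S^1\times\mathrm{pt}$ in the second. Attaching handles along both gives a
contractible manifold with boundary $Y$. Put $\Gamma=\pi_1(Y)$, choose
$p_0\in K_2$, and let $t$ be the class of $K_2$. Surgery on $K_1$ gives a
surjection
\[
 \pi=\pi_1(\p W\setminus K_1,p_0)\longrightarrow
 \pi_1\bigl(Y\#(S^1\times S^2)\bigr)=\Gamma*\langle t\rangle .
\]
Let $R$ and $R'$ be the normal closures in $\pi$ of a meridian of $K_1$ and of
$t$, respectively.

Since $\Gamma$ is non-trivial, perfect and residually finite, it maps onto a
finite non-abelian simple group $Q$. Extend this map to
$\psi\colon\Gamma*\langle t\rangle\to Q$ with $\psi(t)\ne1$, and regard $\psi$
also as a map on $\pi$. Then $\psi(R)=\psi(R')=Q$, and hence
$\psi([R_3,R'])=Q$. Thus there is an element
\[
 w\in R_3\cap R'\qquad\text{with}\qquad\psi(tw)=1 .
\]
We have $w\in\langle x_1,\dots,x_l\rangle_3$ for finitely many conjugates
$x_i$ of the meridian. Represent the $x_i$ by lassos along arcs from $p_0$ to
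points $p_i\in K_1$. By general position the arcs form an embedded star which
meets $K_1\cup K_2$ only in the points $p_i$. Thicken the star to a $2$-disc
$\Delta$ transverse to the link, and then to a box $[-1,1]\times\Delta$
meeting the link exactly in the segments $[-1,1]\times\{p_i\}$, $0\le i\le l$.
The image of $\pi_1(O^T)$ in $\pi$ is $\langle x_1,\dots,x_l\rangle$. So $w$
lifts to $\pi_1(O^T)_3$, and Lemma \ref{lem:samelson} gives an equivariant
family of loops $\gamma_v\colon[-1,1]\to O$, $v\in S^{\C^3}$. After
reparametrization and mollification in the loop parameter, the loops are
smooth and constant near the ends. Both operations preserve equivariance.

Inside $\p W\times\C\subset\p(W\times D^2)$, replace the segment of $K_2$ in
the box by the graph of $\gamma_v$, with the tube
\[
 (s,y)\longmapsto(s,\gamma_v(s)+\eta y),\qquad y\in D(\R^2\oplus\C).
\]
For small $\eta>0$ this is an equivariant family of embeddings of
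$S^1\times D(\R^2\oplus\C)$ which avoid a thin tube about $K_1$. Let $E'$ be
obtained from the product family with fiber $\p(W\times D^2)$ by surgery on
$K_1$ and on these embeddings. As before, it is marked. Since $\gamma_\infty$
is constant, the fiber over $\infty$ has fixed set $Y$ and is standard by
Lemma \ref{lem:standard}. So all fibers are standard.

The fixed set $Y'$ over $0$ is obtained from $Y\#(S^1\times S^2)$ by surgery on
a knot in the conjugacy class of $tw$. Therefore $\pi_1(Y')$ maps onto the
fundamental group of the trace, which is
$(\Gamma*\langle t\rangle)/\langle\!\langle tw\rangle\!\rangle$. Since
$w\in R'$, every homomorphism $\Gamma\to Q$ extends to this group by
$t\mapsto1$. The homomorphism $\psi$ is a further one. This proves
\eqref{eq:count}.
\end{proof}

\subsection{A summand which excludes symmetry}
A closed oriented manifold is \emph{rationally essential} if some map to an
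aspherical complex is non-zero on its rational fundamental class. Homology
spheres of this kind occur in \cite{NW,RT}. We include an elementary
construction.

\begin{lemma}\label{lem:essential}
For each $d\ge3$ there is a compact contractible $(d+1)$-manifold $U$ whose
boundary $\Sigma$ is rationally essential.
\end{lemma}

\begin{proof}
For $d=3$ take $\Sigma=Y\in\cY$. A smooth homology sphere of dimension at
least four bounds a contractible manifold after connected sum with a suitable
homotopy sphere \cite[Theorem 3]{Ke}. So it suffices to pass from a rationally
essential homology $d$-sphere $\Sigma$ to one of dimension $d+1$.

Remove from $\sigma_{d-2}Y$ a tube $S^1\times D^d$ about a loop of infinite
order in $\Gamma=\pi_1(Y)$, and glue in
$S^1\times(\Sigma\setminus\operatorname{int}D^d)$. This does not change the
integral homology. The double mapping cylinder
$(S^1\times B\pi_1\Sigma)\cup_{S^1}B\Gamma$ is aspherical. Over this space the
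new manifold is bordant to $(S^1\times\Sigma)\sqcup\sigma_{d-2}Y$, by
attaching $S^1\times D^d\times[0,1]$. Since $H_{d+1}(B\Gamma)=0$, its
fundamental class maps to that of $S^1\times\Sigma$. This is non-zero by the
Mayer--Vietoris sequence.
\end{proof}

\section{Homotopy groups of the full psc-moduli space}\label{sec:moduli}

Let $M$, $h$ and $F$ be as in Theorem \ref{thm:general}. The action is
effective, so an invariant disc about a point of $F$ is a marking. Fix
$m\in\{1,2\}$ and $j\ge0$, and put
\[
 V=\C^{m+1}\subset\C^3,\qquad C=(\p D^2)^j,\qquad k=2m+1+j .
\]
Fix $Y\in\cY$ and $E'$ as in Proposition \ref{prop:change}, and
$\Sigma=\p U$ as in Lemma \ref{lem:essential} with $d=n-2$. Write
$\sigma=\sigma_{n-5}$.

By the theorems of Grushko and Kurosh, a finitely generated group is a free
product of finitely many freely indecomposable groups. We call them its
\emph{factors}. They are unique up to isomorphism, and an automorphism
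permutes the conjugacy classes of the non-cyclic factors. Using Lemma
\ref{lem:groups}(3), choose $Y_0,\dots,Y_j\in\cY$ whose groups
$\Gamma_i=\pi_1(Y_i)$ are pairwise non-isomorphic. We also require that no
$\Gamma_i$ is isomorphic to a factor of $\pi_1(Y)$, of $\pi_1(\Sigma)$, or of
the fundamental group of a component of $M^T$.

Let $N_0$ be one fiber of $E(Y_0)$ over $\p D^2$. For $r\ge1$ form the
psc-family
\[
 E^r=M\,\#\,\sigma E'\,\#\,\sigma N_0\,\#\,\sigma E(Y_1)\,\#\cdots\#\,
 \sigma E(Y_j)\,\#\,\bigl(\p(U\times D^2)\bigr)^{\#r}
\]
over $S^V\times(D^2)^j$. It is equivariant over $S^V\times C$. By Lemma
\ref{lem:standard}, its fibers lie in the path component of $[h]$ in
$\M^+(M)$.

The actions on the fibers over a point of $\{\infty\}\times C$ and a point of
$\{0\}\times C$ define circles $A_r$ and $A_r'$ in $\Diff(M)$, up to
conjugacy. The marked fixed component $F_r$ of $A_r$ is the connected sum of
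$F$ with a homology sphere, and
\[
 \Pi_r:=\pi_1(F_r)=\pi_1(F)*\pi_1(Y)*\Gamma_0*\cdots*\Gamma_j*
 \pi_1(\Sigma)^{*r}.
\]
The corresponding group $\Pi_r'$ for $A_r'$ has $\pi_1(Y')$ in place of
$\pi_1(Y)$. The other fixed components of both circles are those of the
original action. Finally, consider the bundle of Riemannian manifolds
\begin{equation}\label{eq:borel}
 S(V)\times_T\bigl(E^r|_{\{\infty\}\times C}\bigr)\longrightarrow
 \C P^m\times C .
\end{equation}

\begin{lemma}\label{lem:properties}
These families have the following properties.
\begin{enumerate}
\item Each $A_r$ is maximal. In particular, \eqref{eq:borel} is classified by
a map to $\widehat Z_{A_r}$ and defines a class
$\beta_r\in H_{k-1}(\widehat Z_{A_r})$.
\item $A_r$ is not conjugate to $A_s$ for $s<r$, and $A_r'$ is not conjugate
to $A_s$ for $s\le r$.
\item If $m=2$, then $\beta_r\ne0$.
\item For each $n\ge5$ there is a choice of $(M,h,F)$, independent of $j$, for
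which $\beta_r\ne0$ also when $m=1$.
\end{enumerate}
\end{lemma}

We postpone the proof and first deduce the theorems. For this we compare $\M$
with $\widehat\M$.

\begin{lemma}\label{lem:relative}
The map $\mu_*\colon H_*(\widehat\M,\widehat\cS)\to H_*(\M,\cS)$ is an
isomorphism.
\end{lemma}

\begin{proof}
Let $\mathcal O\subset\M$ be the image of a tube about a metric with isometry
group $G$. We claim that
\[
 H_*(\widehat{\mathcal O},\widehat{\mathcal O}\cap\widehat\cS)\longrightarrow
 H_*(\mathcal O,\mathcal O\cap\cS)
\]
is an isomorphism. If $G$ is finite, then $\mathcal O\cap\cS$ is empty,
$\mathcal O$ is contractible, and $\widehat{\mathcal O}\simeq BG$ is rationally
acyclic. If $G$ is infinite, the deformation retraction of the tube preserves
the set of metrics with infinite isometry group, because it is equivariant.
This set contains the central orbit, so both sides vanish.

The sets $\mathcal O$ form a basis of $\M$. Hence those containing a given
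point form a downward directed poset, whose nerve is contractible. By
\cite[Theorem A.3.1]{Lu}, it follows that any space mapping to $\M$ is weakly
equivalent to the homotopy colimit of the preimages of the sets $\mathcal O$.
We apply this to $\M$, $\cS$, $\widehat\M$ and $\widehat\cS$. On relative
rational singular chains, $\mu$ is then a homotopy colimit of
quasi-isomorphisms, hence a quasi-isomorphism.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:general} and \ref{thm:three}]
Taking the isometry classes of the fibers of $E^r$ gives a continuous map
\[
 f_r\colon\bigl((S^V/T)\times C\bigr)\cup\bigl(\{\infty\}\times(D^2)^j\bigr)
 \longrightarrow\M^+(M).
\]
Collapsing $(D^2)^j$ shows that the domain is homotopy equivalent to the
suspension of the connected complex $\C P^m\wedge C_+$. It is therefore
rationally a wedge of spheres, and its rational Hurewicz map is onto in
positive degrees. Let $a_r\in H_k(\M)$ be the image of the fundamental class
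of $(S^V/T)\times C$. Then $a_r$ lies in the image of \eqref{eq:hur}. We show
that the $a_r$ are linearly independent.

By Lemmas \ref{lem:clopen}, \ref{lem:properties}(1) and \ref{lem:relative}
there are homomorphisms
\[
 \p_s\colon H_k(\M)\to H_k(\M,\cS)\cong H_k(\widehat\M,\widehat\cS)
 \xrightarrow{\ \p\ }H_{k-1}(\widehat\cS)\to H_{k-1}(\widehat Z_{A_s}).
\]
The last arrow is the projection onto the homology of an open and closed
subset. Pull $E^r$ back along the polar coordinate map
$[0,\infty]\times S(V)\times C\to S^V\times C$, and divide by the action of
$T$, which is now free. The resulting bundle of Riemannian manifolds is
classified by a map
\[
 \hat f_r\colon[0,\infty]\times\C P^m\times C\longrightarrow\widehat\M
\]
which covers $f_r$ and sends both ends into $\widehat\cS$. The image of the
relative fundamental class under $\hat f_r$ is the class in
$H_k(\widehat\M,\widehat\cS)$ which corresponds to $a_r$. Its boundary is the
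difference of the two ends, and the end at $\infty$ classifies
\eqref{eq:borel}.

Each end is connected. It lies in $\widehat Z_{A_s}$ if its circle is conjugate
to $A_s$, and is disjoint from $\widehat Z_{A_s}$ otherwise. So Lemma
\ref{lem:properties}(2) gives
\[
 \p_sa_r=0\quad(s<r),\qquad\p_ra_r=\pm\beta_r .
\]
Suppose that all $\beta_r$ are non-zero. Given a non-trivial linear relation
among the $a_r$, we obtain a contradiction by applying $\p_s$ for the least
index $s$ which occurs in it. By Lemma \ref{lem:properties}(3), this proves
Theorem \ref{thm:general}, with $k=5+j$. By Lemma \ref{lem:properties}(4), it
proves Theorem \ref{thm:three}, with $k=3+j$.
\end{proof}

It remains to prove Lemma \ref{lem:properties}.

\begin{proof}[Proof of Lemma \ref{lem:properties}(1)]
We use the following theorem of Browder and Hsiang \cite[Theorem 1.1]{BH}. Let
a circle act smoothly on a closed connected manifold $X$, and let $\pi'$ be
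the quotient of $\pi_1(X)$ by the central subgroup generated by the orbit
class. Then $H_*(X)\to H_*(B\pi')$ factors through the homology of the orbit
space. In particular, a rationally essential manifold whose fundamental group
has trivial center admits no non-trivial circle action.

This applies to $F_r$, or to its orientation cover if $F_r$ is not orientable.
Indeed, that manifold has $\Sigma$ as a connected summand, and its fundamental
group is a non-trivial free product. Since actions lift to the orientation
cover, $F_r$ admits no non-trivial circle action.

Write $A=A_r$, and suppose that $A$ lies in a larger compact connected group
$G$ acting effectively. If $G$ has rank at least two, then $A$ lies in a
$2$-torus. This torus preserves $F_r$ and so fixes it pointwise. It then acts
faithfully on a normal plane of $F_r$, which is impossible.

Hence $G$ is $SU(2)$ or $SO(3)$, with maximal torus $A$. The set $M^G$ has
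codimension at least three. At a point of $F_r\cap M^G$, the normal
representation of $M^G$ contains exactly one plane rotated by $A$, so it is
$\R^3$. Thus $F_r\cap M^G$ is a hypersurface in $F_r$, possibly empty. At a
point of $F'=F_r\setminus M^G$, the $G$-orbit is two-dimensional and transverse
to $F_r$. So
\[
 G/A\times F'\longrightarrow M\setminus M^G,\qquad(gA,x)\longmapsto gx,
\]
is a proper local diffeomorphism, hence a covering. The fundamental group of
each component of $F'$ therefore injects into
$\pi_1(M\setminus M^G)=\pi_1(M)$.

The group $\Pi_r$ acts on the tree dual to the preimage of $F_r\cap M^G$ in the
universal cover of $F_r$. We have just seen that the vertex stabilizers inject
into $\pi_1(M)$. The subgroup $\Gamma_0$ maps trivially to $\pi_1(M)$, since
its summand lies in a disc of $M$. So $\Gamma_0$ acts freely on the vertices.
Being perfect, it preserves the bipartition of the tree and inverts no edge.
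Hence $\Gamma_0$ is free. This is a contradiction, as it is perfect and
non-trivial.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:properties}(2)]
For each of our circles, the marked component is the only fixed component
whose fundamental group has a factor isomorphic to $\Gamma_0$. A conjugation
must therefore match the marked components. For $s<r$ the groups $\Pi_s$ and
$\Pi_r$ have different numbers of factors. The function $|\Hom(-,Q)|$ is
positive and multiplicative under free products. So \eqref{eq:count} gives
\[
 |\Hom(\Pi_r',Q)|>|\Hom(\Pi_r,Q)|\ge|\Hom(\Pi_s,Q)|\qquad(s\le r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:properties}(3)]
Write $A=A_r$ and $\widehat Z=\widehat Z_A$. As in the proof of (2), $N(A)$
preserves $F_r$. By Lemma \ref{lem:clopen} there is thus a bundle
$\mathcal F\to\widehat Z$ with fiber $F_r$, and a normal plane bundle $\nu$ over
$\mathcal F$. We construct a cohomology class on $\widehat Z$ which is non-zero
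on $\beta_r$.

The factor $\Gamma_i$ occurs exactly once in $\Pi_r$ and is its own
normalizer. So restriction defines a homomorphism
$\Out(\Pi_r)\to\Out(\Gamma_i)$. The monodromy of $\mathcal F$ and Lemma
\ref{lem:groups}(2) give classes $\xi_1,\dots,\xi_j\in H^1(\widehat Z)$. By
Proposition \ref{prop:twist}, $\xi_i$ is non-zero on the $i$-th circle of $C$
and zero on the others. Hence $\xi_1\cdots\xi_j$ pulls back to a non-zero
multiple of the top class of $C$. It now suffices to find
$c\in H^4(\widehat Z)$ which is non-zero on $\C P^2\times\mathrm{pt}$, for then
\[
 \langle c\,\xi_1\cdots\xi_j,\beta_r\rangle\ne0 .
\]
Over $\C P^m\times\mathrm{pt}$ the bundle $\mathcal F$ is the product
$\C P^m\times F_r$. For $y\in F_r$, the restriction of $\nu$ to
$\C P^m\times\{y\}$ is the Hopf bundle. Let $x$ be its Euler class.

In case (ii) we have $\chi(F_r)=\chi(F)\ne0$. Let $c$ be the Becker--Gottlieb
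transfer of $p_1(\nu)$, that is, the fiber integral of its product with the
vertical Euler class. It restricts to $\chi(F)x^2\ne0$.

In case (i) we pass to the universal cover $\widetilde F_r$. By Lemma
\ref{lem:groups}(1), every outer automorphism of $\Pi_r$ has a representative
fixing $\Lambda\subset\Gamma_0$ pointwise. The centralizer of $\Lambda$ in
$\Pi_r$ lies in $\Gamma_0$ and so is trivial. Thus each diffeomorphism of $F_r$
has a unique lift to $\widetilde F_r$ which commutes with $\Lambda$. These
lifts define a fiberwise universal cover
$\widetilde{\mathcal F}\to\mathcal F$.

An orientation of $A$ orients $\nu$. So the orientation system of $\nu$ is
pulled back from the local system $\Q^\omega$ on $\widehat Z$ given by
$\omega\colon N(A)\to\Aut(A)=\{\pm1\}$. The Euler class of $\nu|_{F_r}$ is
pulled back from $F$ along the map which collapses the homology sphere. By
(i), it vanishes on $\widetilde F_r$. Since $\widetilde F_r$ is simply
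connected, the Serre spectral sequence gives an exact sequence
\[
 0\to H^2(\widehat Z;\Q^\omega)\to H^2(\widetilde{\mathcal F};\Q^\omega)
 \to H^2(\widetilde F_r).
\]
Hence the Euler class of $\nu$ on $\widetilde{\mathcal F}$ comes from a class
$e\in H^2(\widehat Z;\Q^\omega)$. It restricts to $\pm x$ on
$\C P^m\times\mathrm{pt}$, and we take $c=e^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:properties}(4)]
Let $K'\subset S^3$ be the figure-eight knot with framing $3$, and let
$X=Y(K')$. Then $H_1(X;\Z)=\Z/3$ is generated by the meridian, which lies in
$\Lambda$. By Lemma \ref{lem:groups}(1), every automorphism of $\pi_1(X)$ acts
trivially on $H_1(X;\Z)$.

Put $F=\sigma X$. Let $M$ be the flat $S^2$-bundle over $F$ whose holonomy is
the abelianization $\pi_1(F)\to\Z/3\subset SO(2)$. Let $h$ be locally the
product of a metric on $F$ with a small round metric on $S^2$. This is a
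psc-metric, invariant under rotation of the fibers. The north poles form a
fixed component $F$. The Euler class of its normal bundle has order three in
$H^2(F;\Z)$, so condition (i) holds.

The group $\pi_1(X)$ is the only factor of $\Pi_r$ which is not perfect. Hence
every diffeomorphism of $F_r$ acts trivially on $H_1(F_r;\Z)=\Z/3$. It
therefore acts trivially on the torsion subgroup $\Ext(H_1(F_r;\Z),\Z)$ of
$H^2(F_r;\Z)$, and fixes the Euler class of $\nu|_{F_r}$. An element of $N(A)$
inverting $A$ would change the sign of this class of order three. So $\omega$
is trivial, and the class $e$ constructed above lies in $H^2(\widehat Z;\Q)$.
For $m=1$ we conclude that $\langle e\,\xi_1\cdots\xi_j,\beta_r\rangle\ne0$.
\end{proof}

\end{document}
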